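\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\f}{\varphi}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\let\leq=\leqslant
\let\geq=\geqslant
\numberwithin{equation}{section}

\begin{document}
\title[Right Engel elements and simple Engel groups]{On right Engel elements that are not left Engel,\\ and infinite simple Engel groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Engel element; Engel group; Engel sink; hyperbolic group; Dehn filling}
\subjclass[2020]{20F45, 20F67, 20F50, 20E32}

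\begin{abstract}
An element $g$ of a group $G$ is right Engel if for every $x\in G$ some commutator $[g,x,\dots ,x]$ is trivial, and left Engel if for every $x\in G$ some commutator $[x,g,\dots ,g]$ is trivial. For every odd prime $p$ we construct a $2$-generator $p$-group with a right Engel element that is not left Engel, and does not even have a finite left Engel sink. This answers a question recorded by Robinson and shows that the right Engel elements of a group need not form a subgroup.

By the same method we construct $2$-generator infinite simple Engel $p$-groups, as well as Engel groups in which the elements of finite order do not form a subgroup. We also determine which torsion-free hyperbolic groups are residually Engel. The constructions use iterated Dehn fillings of hyperbolic groups.
\end{abstract}
\maketitle

\section{Introduction}

We write $u^x=x^{-1}ux$ and $[u,x]=u^{-1}u^x$, and we put $[u,{}_1x]=[u,x]$ and $[u,{}_{n+1}x]=[[u,{}_nx],x]$. An element $g$ of a group $G$ is \emph{left Engel} if for each $x\in G$ we have $[x,{}_ng]=1$ for some $n$, and \emph{right Engel} if for each $x\in G$ we have $[g,{}_nx]=1$ for some $n$. If all elements are left Engel, then $G$ is an \emph{Engel group}.

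Heineken \cite{hei} observed that the inverse of a right Engel element is left Engel. Hence right Engel elements are left Engel whenever they form a subgroup. They do form a subgroup in groups with the maximal condition (Baer \cite{bae}), in soluble groups (Gruenberg \cite{gru}), and in many other classes. Two basic questions about arbitrary groups have remained open; see Robinson's book \cite[p.~370]{rob} and Abdollahi's survey \cite[\S\S\,1,\,2]{abd}. Is every right Engel element left Engel? Do the right Engel elements always form a subgroup? The closest earlier result is due to Bludov, who used Grigorchuk's $2$-groups to show that a product of \emph{left} Engel elements need not be left Engel (see \cite[\S\,3.1]{abd}).

Khukhro and Shumyatsky measure how far an element is from being Engel by means of the following notion.

\begin{definition*}
A subset of $G$ is a \emph{left Engel sink} of $g\in G$ if, for each $x\in G$, it contains $[x,{}_ng]$ for all large $n$. A \emph{right Engel sink} is defined in the same way using $[g,{}_nx]$.
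\end{definition*}

In \cite{khu-shu} they consider a finite group with a coprime automorphism of prime order whose fixed points have left (respectively, right) Engel sinks of bounded size, and they find a metanilpotent (respectively, nilpotent) subgroup of bounded index. The two cases need separate proofs, because no direct relation between left and right sinks is available. Our first theorem answers both questions above in the negative. It also shows that an element with trivial right sink need not have a finite left sink. By a $p$-group we mean a group in which all elements have $p$-power order.

\begin{theorem}\label{t-right}
For every odd prime $p$ there is a $2$-generator $p$-group containing an element $a$ of order $p$ such that
\begin{itemize}
\item[\rm (a)] $a^j$ is right Engel if and only if $j\not\equiv -1\pmod p$;
\item[\rm (b)] $a^j$ is left Engel if and only if $j\not\equiv 1\pmod p$;
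\item[\rm (c)] $a$ has no finite left Engel sink.
\end{itemize}
In particular, $a$ is right Engel but not left Engel, and neither the set of right Engel elements nor the set of left Engel elements is closed under inversion.
\end{theorem}

The proof rests on a method for imposing Engel relations on hyperbolic groups, which also produces Engel groups. Recall that finite Engel groups are nilpotent, and that profinite ones are locally nilpotent \cite{wi-ze}. Golod's \cite{gol} finitely generated non-nilpotent Engel groups are residually nilpotent. The next two theorems show that Engel groups can be much further from nilpotent.

\begin{theorem}\label{t-simple}
For every odd prime $p$ there is a $2$-generator infinite simple Engel $p$-group.
\end{theorem}

\begin{theorem}\label{t-tors}
Let $p$ be an odd prime. There is an Engel group containing two $p$-elements whose product has infinite order. For every prime $r\ne p$ there is a periodic Engel group containing two $p$-elements whose product has order divisible by~$r$.
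\end{theorem}

If $[u,{}_kx]=u^{x^j}$ with $k\geq 1$, then $u$ is trivial in every Engel quotient. For torsion-free hyperbolic groups this turns out to be the only obstruction.

\begin{theorem}\label{t-hyp}
The following are equivalent for a torsion-free hyperbolic group $G$:
\begin{itemize}
\item[\rm (a)] $G$ is residually Engel;
\item[\rm (b)] if $u,x\in G$ and $[u,{}_kx]=u^{x^j}$ for some $k\geq 1$ and $j\in\Z$, then $u=1$;
\item[\rm (c)] for every odd prime $p$, every finite subset of $G$ maps injectively to some quotient of $G$ that is an Engel $p$-group.
\end{itemize}
\end{theorem}

The absence of involutions is essential in our proofs, and we do not know whether Theorems~\ref{t-right} and~\ref{t-simple} hold for $2$-groups. The method gives no uniform bound for the lengths of the Engel relations, so it does not settle the corresponding questions on bounded Engel elements or $n$-Engel groups. Juh\'asz and Rips have announced work on non-nilpotent finitely generated $n$-Engel groups; such groups would have infinite simple sections. We know of no published account of that work and make no use of it.

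The construction of periodic groups as limits of hyperbolic groups goes back to Gromov and Olshanskii \cite{ols}. We pass from one group to the next by the Dehn fillings of Osin \cite{osi} and Groves and Manning \cite{gm08}. Two difficulties are specific to Engel relations. First, Engel commutators overlap with themselves too much to satisfy small cancellation conditions. In \S\,\ref{s-mal} we show that they can nevertheless be enclosed in virtually free almost malnormal subgroups, unless they repeat up to conjugacy. Second, a repetition of this kind could never be removed afterwards, so none must be created. In \S\,\ref{s-lift} we show that repetitions in a deep filling come from the original group. Theorems~\ref{t-simple}--\ref{t-hyp} are proved in \S\,\ref{s-engel}, and Theorem~\ref{t-right} in \S\,\ref{s-right}. The tools are collected in \S\,\ref{s-p}.

\section{Preliminaries}\label{s-p}

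Throughout, $p$ is an odd prime. The \emph{Engel sequence} of a pair $(x,z)$ of group elements is defined by
$$z_0=z,\qquad z_{n+1}=z_nxz_n^{-1}.$$
By induction,
\begin{equation}\label{e-eng}
[z^{-1},{}_nx]=(z_n^{-1}x)^{x^{n-1}}\qquad\text{for }n\geq 1.
\end{equation}
The pair $(x,z)$ is \emph{terminating} if $z_n=x$ for some $n$; equivalently, $[z^{-1},{}_nx]=1$ for some $n$. It is \emph{escaping} in $G$ if no two of the pairs $(x,z_n)$, $n\geq 0$, are conjugate in $G$. (Conjugacy of pairs and tuples always means simultaneous conjugacy.) If it is not escaping, then there are $k\geq 1$ and $g\in C_G(x)$ such that
\begin{equation}\label{e-rec}
z_{n+k}=gz_ng^{-1}\qquad\text{for all large }n,
\end{equation}
so the pairs $(x,z_n)$ lie in finitely many conjugacy classes. Here $k,g$ can be replaced by $tk,g^t$ for any $t\geq 1$. A pair that is neither terminating nor escaping is called \emph{recurrent}.

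\begin{lemma}\label{l-resnil}
A residually nilpotent group has no recurrent pairs.
\end{lemma}

\begin{proof}
If \eqref{e-rec} holds, then for large $n$ the element $z_n^{-1}x$ is conjugate to $z_{n+tk}^{-1}x$ for all $t\geq 1$. By \eqref{e-eng} it lies in every term of the lower central series.
\end{proof}

We refer to \cite{bh} for hyperbolic spaces and groups. All our hyperbolic spaces are connected graphs, and groups act on the left. We write $(P|Q)_R$ for the Gromov product and use the four-point definition of $\delta$-hyperbolicity, with $\delta>0$. For an isometry $g$ put
$$\ell(g)=\inf_P d(P,gP),\qquad A_g=\{P\mid d(P,gP)<\ell(g)+8\delta\}.$$
The following standard facts hold with a constant $\kappa$ depending only on $\delta$; see \cite[\S\,2]{cou} and \cite[III.H.1, III.$\Gamma$.3]{bh}.
\begin{itemize}
\item[(H1)] The set $A_g$ is $\kappa$-quasiconvex, and $|d(P,gP)-\ell(g)-2d(P,A_g)|\leq\kappa$ for every point $P$.
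\item[(H2)] If $g$ moves both endpoints of a geodesic $\gamma$ by at most $r$, then it moves every point of $\gamma$ by at most $r+\kappa$. Moreover, there is $t_g\in[-r,r]$ such that $d(g\gamma(t),\gamma(t+t_g))\leq\kappa$ whenever $\gamma(t)$ is at distance at least $r+\kappa$ from the endpoints.
\item[(H3)] For every finite group of isometries there is a point moved by at most $\kappa$ by all its elements.
\end{itemize}

Periodic subgroups of a hyperbolic group are finite. An element of infinite order fixes exactly two boundary points, and two such pairs of points either coincide or are disjoint. The stabilizer of such a pair is virtually cyclic, quasiconvex and almost malnormal. Recall that $H\leq G$ is \emph{almost malnormal} if $H\cap H^g$ is finite for all $g\in G\setminus H$; this relation is transitive.

\begin{lemma}\label{l-double}
There is $C=C(\delta)$ such that, for any isometries $x,z$ of a $\delta$-hyperbolic space, the numbers $\Delta_n=d(A_x,A_{z_n})$ satisfy $\Delta_{n+1}\geq 2\Delta_n-C$. Hence either $\Delta_n\leq C$ for all $n\geq 0$, or $\Delta_n$ grows exponentially.
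\end{lemma}

\begin{proof}
We can assume that $n=0$ and that $\Delta=\Delta_0$ is large compared with $\delta$. Note that $A_{z_1}=zA_x$. Choose $U\in A_x$ and $V\in A_z$ with $d(U,V)\leq\Delta+1$. By (H1),
$$d(U,zU)\geq \ell(z)+2\Delta-\kappa,\qquad d(V,zU)\leq \ell(z)+\kappa+\Delta+1,$$
so $(U|zU)_V\leq\kappa+1$. The quasiconvex sets $A_x$ and $zA_x$ are at distance at least $\Delta$ from $V$. Hence for $P\in A_x$ and $Q\in zA_x$ the products $(P|U)_V$ and $(Q|zU)_V$ are at least $\Delta$ minus a constant depending on $\delta$. By hyperbolicity, $(P|Q)_V\leq\kappa+1+2\delta$. Therefore $d(P,Q)\geq 2\Delta-2(\kappa+1+2\delta)$.
\end{proof}

The first alternative holds whenever $(x,z)$ is a non-escaping pair in a group of isometries. By (H1) it implies, for a constant $C'=C'(\delta)$, that
\begin{equation}\label{e-short}
\begin{gathered}
\text{for each $n\geq 0$ some vertex is moved by both $x$ and $z_n$}\\
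\text{by at most $\max\{\ell(x),\ell(z)\}+C'$.}
\end{gathered}
\end{equation}
In the Cayley graph of a hyperbolic group, \eqref{e-short} leaves only finitely many conjugacy classes for the pairs $(x,z_n)$. So in that case the second alternative holds for every escaping pair.

We next describe the model example of an escaping pair. Let $\Gamma=\langle a\rangle*\langle b\rangle$, where $a$ and $b$ have the same finite order $q\geq 3$. Define an endomorphism $\f$ by
$$\f(a)=a,\qquad \f(b)=bab^{-1}.$$
Then $b_n=\f^n(b)$ is the Engel sequence of $(a,b)$. Let $\Theta$ be the Bass--Serre tree of $\Gamma$, and let $o,o'$ be the vertices fixed by $a,b$. The group $\Gamma$ acts freely and transitively on the edges. Suppose that $1\ne y\in\langle a\rangle$ and that $w\in\Gamma\setminus\langle a\rangle$ has finite order. Each term $w_n$ of the Engel sequence of $(y,w)$ fixes a unique vertex $v_n$. We have $v_{n+1}=w_no$ and
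\begin{equation}\label{e-ray}
[o,v_{n+1}]=[o,v_n]\cup w_n[v_n,o],\qquad d(o,v_{n+1})=2d(o,v_n).
\end{equation}
We call the union of these segments the \emph{ray of} $(y,w)$. Let $\rho$ be the ray of $(a,b)$, and $\rho_k$ its initial segment of length $2^k$.

The $\f$-equivariant map $\Phi\colon\Theta\to\Theta$ that stretches $[o,o']$ over $[o,bo]$ is locally injective. Hence $\Phi$ doubles all distances and $\f$ is injective. We have $\Phi^k[o,o']=\rho_k$. Put $\Theta_k=\Phi^k(\Theta)$.

\begin{lemma}\label{l-model}
\begin{itemize}
\item[\rm (a)] Every $\f^k(\Gamma)$ is almost malnormal in $\Gamma$.
\item[\rm (b)] Suppose that, for every $k$, three given distinct ends of $\Theta$ are ends of a common $\Gamma$-translate of $\Theta_k$. Then each of them is a $\Gamma$-translate of the end of $\rho$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By transitivity we can assume that $k=1$. If $\f(\Gamma)\cap g\f(\Gamma)g^{-1}$ is infinite, then it contains an element of infinite order, whose axis lies in $\Theta_1\cap g\Theta_1$. Take a segment of length $2$ of this axis centred at a translate of $o'$. It has the form $h\rho_1=gh'\rho_1$ with $h,h'\in\f(\Gamma)$. Then $h^{-1}gh'$ lies in $\langle b\rangle$ and preserves $\{o,bo\}$. Since $q\geq 3$, it is trivial.

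(b) The median $v$ of the three ends is a branch vertex of each of these translates. Hence the ray from $v$ to one of the ends begins with a translate of $\rho_k$, traversed in one of the two directions. In either case, by \eqref{e-ray}, it begins with $h\rho_{k-1}$ for some $h\in\Gamma$ with $ho=v$. There are only $q$ such elements $h$, so one of them works for all $k$.
\end{proof}

Finally, we recall Dehn fillings. Let $H$ be an infinite quasiconvex almost malnormal subgroup of a hyperbolic group $G$. Then $G$ is hyperbolic relative to $H$ by \cite[Theorem~7.11]{bow}. Fix a finite generating set $S$ of $G$ such that $S\cap H$ generates $H$. The \emph{cusped space} $X$ of \cite{gm08} has the vertices $(g,k)$ for $g\in G$ and $k=0,1,2,\dots$. The vertices $g=(g,0)$ span the Cayley graph of $G$. Each $(g,k)$ is joined to $(g,k+1)$, and for $k\geq 1$ also to $(gh,k)$ whenever $1\ne h\in H$ has length at most $2^k$ with respect to $S\cap H$.

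The graph $X$ is locally finite and hyperbolic. The \emph{depth} of a point is its distance from the Cayley graph. The \emph{horoball} of a coset $gH$ is the subgraph spanned by the vertices $(gh,k)$ with $h\in H$; its stabilizer is $gHg^{-1}$. A path can leave a horoball only at depth $0$. Therefore
\begin{equation}\label{e-horo}
\begin{gathered}
\text{an element moving a point of depth greater than $r$ by at most $r$}\\
\text{stabilizes the horoball containing that point.}
\end{gathered}
\end{equation}
A geodesic ray contained in a horoball has unbounded depth. An element of $G$ of infinite order has the same fixed points in $\partial X$ as its square, and it has only one such point if it lies in $H$.

\begin{theorem}\label{t-fill}
Let $N_1,N_2,\dots$ be normal subgroups of finite index in $H$ such that
\begin{itemize}
\item[\rm (N1)] every non-trivial element of $H$ lies in only finitely many $N_i$.
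\end{itemize}
Let $R_i$ be the normal closure of $N_i$ in $G$, and let $G_i=G/R_i$.
\begin{itemize}
\item[\rm (a)] For large $i$ the group $H/N_i$ embeds in $G_i$, the group $G_i$ is hyperbolic, and the cusped space $X_i$ of $(G_i,H/N_i)$ with respect to the image of $S$ is $\delta$-hyperbolic, with $\delta$ independent of $i$.
\item[\rm (b)] Given $r$, for large $i$ the natural map $X\to X_i$ takes the ball of radius $r$ about $1$ isometrically onto the ball of radius $r$ about $1$.
\item[\rm (c)] For large $i$ the group $R_i$ is the free product of the subgroups $tN_it^{-1}$, where $t$ runs over some left transversal of $HR_i$ in $G$.
\end{itemize}
\end{theorem}

Parts (a) and (b) are contained in \cite{osi,gm08} and the appendix to \cite{ago}; see \cite[\S\,2, Theorem~2.19]{gm18}. Part (c) is \cite[Theorem~2.5]{sun} and is needed only for Theorem~\ref{t-tors}.

\section{Constructing almost malnormal subgroups}\label{s-mal}

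\begin{prop}\label{p-mal}
Let $G$ be a hyperbolic group without involutions, and let $(x,z)$ be an escaping pair in which $x$ has finite order. Then for some $n$ the elements $x,z_n$ lie in a quasiconvex almost malnormal subgroup $H$ that has a finite normal subgroup $E$ with $H/E\cong C_q*C_q$, where $q\geq 3$.
\end{prop}

\begin{proof}
We work in a Cayley graph of $G$ and write $|g|=d(1,g)$. Bounded quantities are bounded independently of $n$.

\begin{lemma}\label{l-xi}
The sequences $z_n$ and $z_n^{-1}$ converge to the same point $\xi\in\partial G$, and the points $\xi,x\xi,x^2\xi$ are distinct. The $z_n$ are at bounded distance from a ray $[1,\xi)$, and $z_n^{-1}\xi\to x\xi$.
\end{lemma}

\begin{proof}
The numbers $\Delta_n$ of Lemma~\ref{l-double} grow exponentially. Since $\ell(z_n)=\ell(x)$ for $n\geq 1$, by (H1) we have $|z_n|=2d(1,A_{z_n})+O(1)$. Hence $|z_n|$ also grows exponentially, and the midpoint of $[1,z_n]$ is at bounded distance from $A_{z_n}$.

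Since $d(z_n,z_{n+1}^{\pm1})=|x^{\pm1}z_n^{-1}|=|z_n|+O(1)$, we have $(z_n|z_{n+1}^{\pm1})_1=|z_{n+1}|/2+O(1)$. Repeated use of hyperbolicity gives
\begin{equation}\label{e-cauchy}
(z_n|z_m)_1\geq\inf_{j>n}\big(|z_j|/2-(j-n)\delta\big)-O(1)\qquad\text{for }m>n.
\end{equation}
Thus $z_n$ and $z_n^{-1}$ converge to a point $\xi$. Since $|z_j|/2-j\delta\to\infty$, the infimum in \eqref{e-cauchy} is at least $|z_n|/2$ for infinitely many $n$. For these $n$ the midpoint of $[1,z_n]$ is at bounded distance from $[1,\xi)$. If $x$ fixed $\xi$, then this ray would lie in a bounded neighbourhood of $A_x$ by (H1), contrary to $\Delta_n\to\infty$. So $x\xi\ne\xi$. As $x$ has odd order, $\xi,x\xi,x^2\xi$ are distinct.

It follows that $(z_n^{-1}|xz_n^{-1})_1$ is bounded, that is, $|z_{n+1}|=2|z_n|+O(1)$. Now \eqref{e-cauchy} gives $(z_n|\xi)_1\geq|z_n|-O(1)$, so the $z_n$ are at bounded distance from $[1,\xi)$. Finally, $(z_n^{-1}\xi\,|\,xz_n^{-1})_1=(\xi|z_{n+1})_{z_n}\to\infty$, while $xz_n^{-1}\to x\xi$.
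\end{proof}

\begin{lemma}\label{l-stab}
The stabilizer $E$ of $\xi$ is finite. It is normalized by $x$, and by $z_n$ for all large $n$.
\end{lemma}

\begin{proof}
An element $e\in E$ moves the points of $[1,\xi)$ a bounded distance, so $z_n^{-1}ez_n$ takes finitely many values. Let $e'$ be a value taken infinitely often. Then $e'$ fixes $\lim z_n^{-1}\xi=x\xi$. It also fixes $\xi$, because $e'z_n^{-1}=z_n^{-1}e$ for infinitely many $n$. If $e$ had infinite order, then $e'$ and $xe'x^{-1}$ would have exactly one common fixed point, which is impossible. Thus $E$ is periodic, and hence finite. We have also shown that $z_n^{-1}Ez_n\leq E\cap xEx^{-1}$ for large $n$. It remains to compare orders.
\end{proof}

Put $B=E\langle x\rangle$ and $q=|B:E|\geq 3$. For large $n$ let
$$H_n=E\langle x,z_n\rangle=\langle B,\,z_{n-1}Bz_{n-1}^{-1}\rangle.$$
For $u\in B\setminus E$ we have $u\xi\ne\xi$, so the products $(z_n^{\pm1}|uz_n^{\pm1})_1$ are bounded, whereas $|z_n|\to\infty$. Hence for large $n$ the broken geodesics labelled by the words $z_nu_1z_n^{-1}u_2z_nu_3\cdots$ with $u_j\in B\setminus E$ are uniform quasigeodesics. So there is $m$ such that for all $n\geq m$ the subgroup $H_n$ is quasiconvex and
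$$H_n=B*_Ez_{n-1}Bz_{n-1}^{-1}.$$

We identify $H_m/E$ with $\Gamma$ by $x\mapsto a$, $z_m\mapsto b$. Then $H_{m+k}/E=\f^k(\Gamma)$. The limit set of $H_m$ is identified with the space of ends of $\Theta$, and $\xi$ with the end of $\rho$. For $h\in H_m$, the limit set of the coset $hH_{m+k}$ consists of the ends of $h\Theta_k$. It remains to show that some $H_n$ is almost malnormal.

\begin{lemma}\label{l-coset}
Let $n\geq m$ and $g\in G$. If the limit set of $gH_n$ contains $\xi$, then it contains $x\xi$ and $x^2\xi$.
\end{lemma}

\begin{proof}
Let $\D$ be the set of cosets $gH_n$ whose limit set contains $\xi$. By quasiconvexity and Lemma~\ref{l-xi}, there is $r$, independent of $gH_n\in\D$, such that $z_j^{-1}gH_n$ meets the ball of radius $r$ about $1$ for all large $j$. Only finitely many cosets meet this ball, so $\D$ is finite. Suppose that a coset equals $z_j^{-1}gH_n$ for infinitely many $j$. Then its limit set contains $\lim z_j^{-1}g=\xi$ and $\lim z_j^{-1}\xi=x\xi$. Thus $z_j^{-1}\D\subseteq\D\cap x\D$ for large $j$, whence $x\D=\D$.
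\end{proof}

Suppose that for every $n\geq m$ there is $g_n\notin H_n$ such that $H_n\cap g_nH_ng_n^{-1}$ is infinite. Then $g_n\notin H_m$ by Lemma~\ref{l-model}(a). The intersection contains an element of infinite order, whose axis in $\Theta$ lies in $\Theta_{n-m}$. Multiplying $g_n$ on the left by an element of $H_n$, we can assume that this axis contains $\rho_{n-m}$. As $n\to\infty$, one end of the axis tends to $\xi$, while the other stays outside a fixed neighbourhood of $\xi$.

Both ends lie in the limit set of $g_nH_j$ for $m\leq j\leq n$. By quasiconvexity, for each fixed $j$ the cosets $g_nH_j$ are at bounded distance from $1$, so there are finitely many of them. Along a diagonal subsequence each of them is eventually constant. We obtain $g\notin H_m$ and elements $h_j\in H_m$ such that the limit set of $gh_jH_j$ contains $\xi$ for every $j\geq m$.

By Lemma~\ref{l-coset}, the three points $g^{-1}\xi$, $g^{-1}x\xi$, $g^{-1}x^2\xi$ are ends of $h_j\Theta_{j-m}$ for every $j$. By Lemma~\ref{l-model}(b), $g^{-1}\xi=h\xi$ for some $h\in H_m$. But then $gh\in E\leq H_m$, a contradiction.
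\end{proof}

\section{Lifting recurrent pairs}\label{s-lift}

We now define the property that is carried through the construction.

\begin{definition*}
A hyperbolic group $G$ equipped with homomorphisms $\tau\colon G\to\Z$ and $\chi\colon G\to\Z/p\Z$ is \emph{admissible} if
\begin{itemize}
\item[(A1)] for every finite subgroup $E$, both $E$ and $N_G(E)/C_G(E)$ are $p$-groups;
\item[(A2)] if $x,z\in\ker\tau$ and $(x,z)$ is recurrent in $G$, then $x^p=1$, and either $z^p\ne1$ or $\chi(z)=1$.
\end{itemize}
\end{definition*}

The homomorphisms are needed only for Theorem~\ref{t-right}. If both are trivial, then (A2) says that there are no recurrent pairs, as we see by applying it to $(x,z_1)$. Condition (A1) implies that virtually cyclic subgroups are nilpotent. Indeed, an infinite one has no involutions and so has the form $E\rtimes\Z$ with $E$ finite; by (A1) it is a finite $p$-group modulo its centre.

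\begin{prop}\label{p-lift}
Let $G$ be admissible, and let $H$ be an infinite virtually free quasiconvex almost malnormal subgroup. Let $N_i\leq\ker\tau\cap\ker\chi$ be normal subgroups of $H$ of $p$-power index satisfying {\rm (N1)} and the following condition:
\begin{itemize}
\item[\rm (N2)] if two tuples of elements of $H$, each generating a finite subgroup, are conjugate modulo $N_i$ for infinitely many $i$, then they are conjugate in $H$.
\end{itemize}
Then the groups $G_i$ of Theorem~\ref{t-fill}, with the induced homomorphisms, are admissible for all large $i$.
\end{prop}

Groves and Manning \cite{gm18} used limits of the spaces $X_i$ to study splittings of fillings, and they also studied finite subgroups of fillings. We shall use a limit that is a $\Lambda$-tree, in which only bounded distances are neglected.

\begin{proof}
We can assume that $H\ne G$, since finite $p$-groups are admissible. Suppose that infinitely many $G_i$ are not admissible, and fix a non-principal ultrafilter containing the set of such $i$. The words `almost all' refer to this ultrafilter, and a sequence is called bounded if it is bounded on a set in the ultrafilter. Let $\bG$ and $\bH$ be the ultraproducts of the $G_i$ and of the $H/N_i$.

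By Theorem~\ref{t-fill}(b), $G$ embeds in $\bG$ as the subgroup of elements that move the vertex $1$ a bounded distance. Likewise, a sequence of geodesics in the $X_i$ passing at bounded distance from $1$ has a limit geodesic in $X$. The stabilizers of horoballs of $X_i$ are finite $p$-groups.

\begin{lemma}\label{l-conj}
Let $\ba,\bb$ be finite tuples of elements of $G$ that are conjugate in $\bG$. Suppose that either $\ba$ generates a finite group, or no $\bG$-conjugate of $\ba$ lies in $\bH$. Then $\ba$ and $\bb$ are conjugate in $G$.
\end{lemma}

\begin{proof}
Let $\bb=\ba^{g_i}$ in $G_i$. By (H2) the entries of $\ba$ move every point of a geodesic $[1,g_i]$ by at most some $r$ independent of $i$. Let $1=v_0,v_1,\dots,v_m=g_i$ be its successive vertices of depth $0$. Each tuple $\ba^{v_j}$ is the image of a unique tuple $\ba_j$ with entries in the finite set $\{g\in G\mid d_X(1,g)\leq r\}$.

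Suppose that $\ba$ and $\bb$ are not conjugate in $G$. For each $i$ choose $j$ such that $\ba_j$ and $\ba_{j+1}$ are not conjugate in $G$. For almost all $i$ these are the same two tuples $\ba',\ba''$. The elements $t_i=v_j^{-1}v_{j+1}$ define $t\in\bG$ conjugating $\ba'$ to $\ba''$, so $t\notin G$. Hence the geodesics $v_j^{-1}[v_j,v_{j+1}]$ have unbounded length and lie in the horoball containing $1$. In particular, $t\in\bH$.

The limit of these geodesics is a ray in the horoball of $H$ in $X$, and the entries of $\ba'$ move its points by at most $r$. By \eqref{e-horo}, $\ba'$ lies in $H$. By symmetry, so does $\ba''$. By the hypothesis on $\ba$, both tuples now generate finite groups. They are conjugate in $\bH$, hence in $H$ by (N2), a contradiction.
\end{proof}

\begin{lemma}\label{l-a1}
Almost all $G_i$ satisfy {\rm (A1)}. In particular, $\bG$ has no involutions.
\end{lemma}

\begin{proof}
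Take any finite subgroups $E_i\leq G_i$ and any elements $g_i\in N_{G_i}(E_i)$. Let $P_i$ be a point given by (H3) for $E_i$. By (H2), $E_i$ moves every point of $[P_i,g_iP_i]$ by at most $2\kappa$. If almost all these geodesics stay at depth greater than $2\kappa$, then $E_i\langle g_i\rangle$ stabilizes a horoball and is a finite $p$-group.

Otherwise, after conjugation, the $E_i$ move $1$ a bounded distance. Then almost all $E_i$ are isomorphic images of one finite subgroup $E\leq G$, and almost all $g_i$ induce the same automorphism of $E$. By Lemma~\ref{l-conj} this automorphism is induced by an element of $G$. It remains to apply (A1) in $G$.
\end{proof}

Let $\Lambda$ be the quotient of the ultrapower of $\mathbb R$ by the convex subgroup of bounded elements. It is a divisible ordered abelian group. Let $\T$ be the set of sequences of points $P_i\in X_i$, where two sequences at bounded distance are identified. Then $\T$ is a geodesic $0$-hyperbolic $\Lambda$-metric space, that is, a $\Lambda$-tree; see \cite[Chapters~2 and~3]{chi} for the elementary theory. The group $\bG$ acts on $\T$ by isometries. By (H1), the translation length of $g=(g_i)$ is the class of $(\ell(g_i))$. When this length is positive, the axis of $g$ is the image of $(A_{g_i})$.

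A point of $\T$ is called \emph{thick} if it is represented by a sequence of bounded depth. The thick points form the orbit of $1$, and the stabilizer of $1$ is $G$. The \emph{horoballs} of $\T$ are the images of sequences of horoballs. A point that is not thick lies in exactly one horoball. The stabilizers of horoballs are the conjugates of $\bH$, and their elements have translation length $0$ by (H3). We say that an element \emph{reverses} a segment if it interchanges its two distinct endpoints.

\begin{lemma}\label{l-tree}
Let $P$ be a thick point of a horoball $\B$ of $\T$.
\begin{itemize}
\item[\rm (a)] The elements of $\bG$ that fix $P$ and stabilize $\B$ form a conjugate of $H$.
\item[\rm (b)] If such an element fixes pointwise a segment having $P$ in its interior, then it has finite order.
\item[\rm (c)] A segment of $\T$ that is reversed by an element of $\bG$ lies in a horoball and has no thick interior points.
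\end{itemize}
\end{lemma}

\begin{proof}
In (a) and (b) we can assume that $P=1$ and that the stabilizer of $\B$ is $\bH$.

(a) Let $g\in G\cap\bH$. In $X_i$ it moves $(1,k)$ by at most $1$ when $k$ is large. By (H2) it moves all the vertices $(1,k)$ by at most a constant independent of $i$ and $k$. The same then holds in $X$, and $g\in H$ by \eqref{e-horo}.

(b) By (H2) the element moves the points of the geodesics representing the segment a uniformly bounded distance. It therefore fixes both ends of their limit, which is a bi-infinite geodesic in $X$. Since it lies in $H$, it has finite order.

(c) Let $s$ reverse a segment $J$ with midpoint $M$. Then $s^2$ fixes $J$ pointwise, so $s$ cannot have odd order. By Lemma~\ref{l-a1} it has infinite order. If $M$ is thick, then we can assume that $M=1$. Then $s\in G$, and $s$ interchanges the two ends of a limit geodesic in $X$. This is impossible, since $s$ and $s^2$ have the same fixed points in $\partial X$.

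Thus $M$ lies in a unique horoball $\B'$, which is stabilized by $s$. By (b) applied to $s^2$, no interior point of $J$ is a thick point of $\B'$. The geodesics representing $J$ can leave the corresponding horoballs only at depth $0$. Hence $J\subseteq\B'$.
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{l-length}
If $(x^{(i)},z^{(i)})$ is a recurrent pair in $G_i$ for almost all $i$, then the sequence $\ell(x^{(i)})$ is bounded.
\end{lemma}

\begin{proof}
Let $x,z\in\bG$ be the corresponding elements, and suppose that $x$ has translation length $\ell>0$ on $\T$. Let $A$ be its axis. For $n\geq1$ the element $z_n$ has translation length $\ell$ and axis $A_n=z_{n-1}A$. By Lemma~\ref{l-double} the intersection $I_n=A\cap A_n$ is not empty.

\smallskip
\emph{Step 1: $I_n$ is a segment whose length $D_n$ is at most an integer multiple of $\ell$.}

Let $P\in I_n$. If $x^mP,x^{-m}P\notin I_n$ for some $m\geq1$, then
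$$I_n=[x^{-m}P,x^mP]\cap[z_n^{-m}P,z_n^mP],$$
as required. Otherwise $I_n$ contains $y^mP$ for all $m\geq 1$, where $y$ is one of $x,x^{-1}$. Choose an integer $k$, independent of $i$, that exceeds the number of elements of $G_i$ moving any given point of depth at most $\kappa$ by at most $4\kappa$. Take $m=20(k+1)$, and represent $[P,y^mP]$ by geodesics $\gamma$ in the $X_i$.

We now argue in $X_i$ for almost all $i$, and omit the index $i$. The elements $y,y^2,\dots,y^k$ and $z_n$ move the endpoints of $\gamma$ by at most $(k+1)\ell(x)$, while $\gamma$ has length at least $(m-1)\ell(x)$. By (H2) they act on the middle part of $\gamma$ as translations, with error at most $\kappa$. Let $\gamma(t)$ be the midpoint. Some point $v$ between $\gamma(t)$ and $\gamma(t+t_y)$ has depth at most $\kappa$, since otherwise $y$ would stabilize a horoball. The commutators $[y^j,z_n]$, $1\leq j\leq k$, move $v$ by at most $4\kappa$, so two of them coincide. Thus $z_n$ commutes with a non-zero power of $x$, and $x$ has infinite order by (H3). Hence $\langle x,z_n\rangle$ is a virtually cyclic subgroup of $G_i$. By Lemma~\ref{l-a1} it is nilpotent, so the pair is terminating, a contradiction.

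\smallskip
\emph{Step 2: $D_n\geq\ell$ for all $n\geq 1$, and $D_n=\ell$ for some $n$.}

We have $A_n\cap A_{n+1}=z_nI_n$. The subtrees $A,A_n,A_{n+1}$ meet pairwise, so
\begin{equation}\label{e-helly}
I_{n+1}\cap A_n=I_n\cap z_nI_n\ne\varnothing.
\end{equation}
Hence $D_n\geq\ell$. Suppose that $D_n>\ell$. Then $I_n\cap z_nI_n$ is a non-degenerate segment. Beyond one of its ends $A$ continues along $A_n$, and beyond the other $A_{n+1}$ does. So $I_{n+1}=I_n\cap z_nI_n$ by \eqref{e-helly}, and $D_{n+1}=D_n-\ell$. By Step~1 this cannot happen for all $n$.

\smallskip
\emph{Step 3: for a suitable $n$, all the elements $s_k=x^{k+2}z_{n+k}x^{-k}$, $k\geq0$, reverse one segment $J\subseteq A$ of length $\ell$ with thick endpoints.}

Suppose that $D_n=\ell$. Choose $y\in\{x,x^{-1}\}$ and a coordinate on $A$ such that
$$I_n=[0,\ell],\qquad z_n(0)=\ell,\qquad y(t)=t+\ell.$$
By \eqref{e-helly}, the segments $I_{n+1}$ and $z_n^{-1}I_{n+1}$ of $A$ meet $I_n$ exactly in the points $\ell$ and $0$, respectively. Therefore $I_{n+1}=[\ell,\ell+D_{n+1}]$ and
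\begin{equation}\label{e-flip}
z_n(-t)=\ell+t\qquad\text{for }0\leq t\leq D_{n+1}.
\end{equation}
Since $D_{n+1}\geq\ell$, the element $y^{-2}z_n$ reverses $J=[-\ell,0]$. By Lemma~\ref{l-tree}(c), $J$ lies in a horoball $\B$. The point $0$ lies in the two distinct horoballs $\B$ and $y\B$, so it is thick, and so is $-\ell$.

If $D_{n+1}>\ell$, then $y^{-3}z_n$ reverses a segment with midpoint $-\ell$, contrary to Lemma~\ref{l-tree}(c). Thus $D_{n+1}=\ell$ and $I_{n+1}=[\ell,2\ell]$. By \eqref{e-flip}, $z_nyz_n^{-1}$ takes $2\ell$ to $\ell$. Hence $z_{n+1}$ and $x$ translate in opposite directions along $I_{n+1}$.

Replacing $n$ by $n+1$, we can therefore assume that $y=x^{-1}$. Then $z_{n+1}(\ell)=2\ell$, so the same situation occurs for $n+1$, with the origin moved to $\ell$. By induction, \eqref{e-flip} gives $z_{n+k}(k\ell-t)=(k+1)\ell+t$ for $0\leq t\leq\ell$. This means that $s_k$ reverses $J$.

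\smallskip
\emph{Step 4: the contradiction.}

Each $s_k$ fixes the midpoint of $J$, which is not thick. So $s_k$ stabilizes the horoball $\B$ containing $J$. The definition of the Engel sequence gives $s_{k+1}=xs_kxs_k^{-1}x$. Hence $xs_{k+1}^{-1}x=s_kx^{-1}s_k^{-1}$, and therefore
$$s_{k+2}s_k=x(s_{k+1}s_k)x^{-1}.$$
Both $s_{k+1}s_k$ and $s_{k+2}s_k$ fix $J$ pointwise. Thus $s_{k+1}s_k$ fixes $J\cup x^{-1}J=[-\ell,\ell]$ pointwise, and it has finite order by Lemma~\ref{l-tree}(b). In particular, $s_1s_0$, $s_2s_1$ and $s_2s_0$ have finite order.

Let $W=\langle s_0,s_1,s_2\rangle$, and let $W_0$ be its subgroup of index $2$ that fixes $J$ pointwise. By Lemma~\ref{l-tree}(a), $W_0$ embeds in $H$. So $W$ is virtually free, and it is the fundamental group of a finite graph of finite groups \cite{kps}. Consequently, if $U$ is the subgroup generated by the elements of finite order in $W$, then $W/U$ is free. In $W/U$ we have $s_0=s_1^{-1}=s_2=s_0^{-1}$, whence $s_0\in U$. But all elements of finite order have odd order, so $U\leq W_0$. This is a contradiction.
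\end{proof}

We return to the proof of Proposition~\ref{p-lift}. By Lemma~\ref{l-a1}, almost all $G_i$ contain a recurrent pair $(x^{(i)},z^{(i)})$ violating (A2). If $(x^{(i)})^p\ne1$, we replace $z^{(i)}$ by the next term of the Engel sequence. Then $z^{(i)}$ is either conjugate to $x^{(i)}$ or of finite order. By Lemma~\ref{l-length} and (H3), both $\ell(x^{(i)})$ and $\ell(z^{(i)})$ are bounded.

By \eqref{e-short} there is $r$, independent of $i$ and $n$, such that $x^{(i)}$ and $z^{(i)}_n$ move some vertex by at most $r$. They cannot stabilize a common horoball, since every pair in a finite $p$-group is terminating. So this vertex has depth at most $r$, and the pair is conjugate to one that moves $1$ by at most $3r$.

Let $x,z\in\bG$ be the corresponding elements. We have shown that every $(x,z_n)$ is conjugate in $\bG$ to a member of one finite set $\Sigma\subseteq G\times G$, and that none of them is conjugate into $\bH$. After conjugation we can assume that $x,z\in G$. By Lemma~\ref{l-conj}, every $(x,z_n)$ is conjugate to a member of $\Sigma$ in $G$. Thus $(x,z)$ is not escaping in $G$. It is not terminating, because almost all its images are not. So it is a recurrent pair in $G$ violating (A2), a contradiction.
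\end{proof}

\section{Completion of the proofs for Engel groups}\label{s-engel}

\begin{lemma}\label{l-resp}
Let $G$ be admissible, and let $H\leq\ker\tau$ have a finite normal subgroup $E$ such that $H/E$ is isomorphic to $\Z$ or to $C_q*C_q$. Then $H$ has a free normal subgroup of $p$-power index. It also has normal subgroups $N_i\leq\ker\chi$ of $p$-power index satisfying {\rm (N1)} and {\rm (N2)}.
\end{lemma}

\begin{proof}
By (A1), $|E|$ and $q$ are powers of $p$. So $H$ has a normal subgroup $E\rtimes F$ of $p$-power index with $F$ free. Again by (A1), $C_F(E)$ is a normal subgroup of $p$-power index in $E\rtimes F$. Its core in $H$ is a free normal subgroup of $p$-power index. Hence $H$ embeds in its pro-$p$ completion $\widehat H$. Let $N_1\geq N_2\geq\cdots$ be normal subgroups contained in $\ker\chi$ that form a base at $1$ of the pro-$p$ topology of $H$. Then (N1) holds.

By compactness, two tuples as in (N2) are conjugate by some $h\in\widehat H$. If they lie in $E$, then $h$ can be chosen in $H$, because the centralizer of $E$ is open. Otherwise $H/E\cong C_q*C_q$. After conjugating each tuple in $H$, we can assume that their images in $H/E$ generate non-trivial subgroups of free factors. The abelianization shows that the factor is the same for both. The free factors of the free pro-$p$ product $\widehat H/E$ are malnormal \cite[Theorem~9.1.12]{rz}. So $hE$ lies in this finite factor, and $h\in H$.
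\end{proof}

\begin{prop}\label{p-limit}
Let $G$ be admissible, and let $\Omega$ be a finite subset of $G$. Then $G$ has a quotient $Q$, through which $\tau$ and $\chi$ factor, such that $\Omega$ maps injectively to $Q$ and the kernel $K$ of $\tau\colon Q\to\Z$ has the following properties:
\begin{itemize}
\item[\rm (a)] $K$ is a $p$-group;
\item[\rm (b)] if $x,z\in K$ and $(x,z)$ is not terminating, then $x^p=1$, and either $z^p\ne1$ or $\chi(z)=1$.
\end{itemize}
In particular, if $\tau$ and $\chi$ are trivial, then $Q$ is an Engel $p$-group.
\end{prop}

\begin{proof}
Enumerate the pairs of elements of $\ker\tau$. We construct a chain of admissible quotients of $G$, treating one pair at a time. Let $(x,z)$ be the image of the next pair in the current group. We perform at most two fillings.

If $x$ has infinite order, we first fill along the stabilizer $H$ of its pair of fixed boundary points. This subgroup is finite-by-$\Z$ and lies in $\ker\tau$. Afterwards $x$ has finite order. If $(x,z)$ is now escaping, we fill along the subgroup $H$ given by Proposition~\ref{p-mal}. This subgroup is generated by elements of finite order and so lies in $\ker\tau$. Afterwards $x$ and some $z_n$ lie in a finite $p$-group, so $(x,z)$ is terminating. In both cases we use the subgroups $N_i$ of Lemma~\ref{l-resp}. By Proposition~\ref{p-lift} and Theorem~\ref{t-fill}, we can choose $i$ so that the quotient is admissible, $\Omega$ still maps injectively, and Theorem~\ref{t-fill}(c) applies.

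Let $Q$ be the direct limit of the chain. Every element of $\ker\tau$ acquires finite order in some admissible group, which gives (a). Every pair is non-escaping from some stage on. If it is not terminating in $Q$, then it is recurrent at all these stages. A relation $z^p=1$ in $Q$ already holds at some stage, so (b) follows from (A2). The last assertion follows from \eqref{e-eng} and from (b) applied to $(x,z_1)$.
\end{proof}

In the rest of this section $\tau$ and $\chi$ are trivial.

\begin{proof}[Proof of Theorem~\ref{t-hyp}]
Clearly (c) implies (a). If $[u,{}_kx]=u^{x^j}$, then $[u,{}_{tk}x]=u^{x^{tj}}$ for all $t\geq1$. Hence (a) implies (b).

Assume (b), and suppose that $(x,z)$ is recurrent. Then $x\ne1$, so $C_G(x)$ is cyclic and we can take $g\in\langle x\rangle$ in \eqref{e-rec}. By \eqref{e-eng}, for large $n$ the element $u=[z^{-1},{}_nx]\ne 1$ satisfies $[u,{}_kx]=u^{x^j}$ for some $j$. This contradicts (b). Hence $G$ is admissible, and (c) follows from Proposition~\ref{p-limit}.
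\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-simple}]
The free group $G$ with basis $a,b$ is admissible by Lemma~\ref{l-resnil}. Let
$$h_j=a^jba^{j+4}ba^{-j}\quad(j=0,1,2,3),\qquad H=\langle h_0,h_1,h_2,h_3\rangle.$$
The Stallings graph of $H$ is a path labelled $a^3$, with a circuit labelled $ba^{j+4}b$ attached at its $j$th vertex. So the $h_j$ form a basis of $H$. Every non-trivial cyclically reduced closed path runs through one of these circuits, and the label of each circuit can be read from only one vertex. Hence a non-trivial cyclically reduced word labels at most one closed path, which means that $H$ is malnormal. It is quasiconvex, being finitely generated. Since $p$ is odd, $h_0$ and $h_1$ generate $G$ modulo $G'G^p$.

Let $L=\langle h_2,h_3\rangle$. It is well known that every finite subset of $H=L*\langle h_0,h_1\rangle$ is mapped injectively by some retraction $H\to L$; this follows from Baumslag's lemma on big powers \cite{bau}. Precede these retractions by the monomorphism $H\to H$ that fixes $L$ pointwise and takes $h_0,h_1$ to $h_0^p,h_1^p$. Follow them by suitable homomorphisms of $L$ onto finite $p$-groups. The kernels $N_i$ of the resulting maps satisfy (N1), and the images of $h_0,h_1$ in $H/N_i$ are $p$th powers. Condition (N2) holds because $H$ is torsion-free.

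By Proposition~\ref{p-lift}, for large $i$ the group $G_i$ is admissible. It is non-trivial, and it has no quotient of order $p$. By Proposition~\ref{p-limit}, it maps onto a non-trivial Engel $p$-group. This $2$-generator group has a simple quotient. The quotient is a $p$-group whose order is not $p$, so it is infinite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-tors}]
Let $Z=\mathbb Q$ or $Z=\Z/r\Z$. We first show that a central extension $\widetilde G$ of $G$ with kernel $Z$ descends along each filling $G\to G/R$ used in Proposition~\ref{p-limit}. Here $R$ is the normal closure of a normal subgroup $N$ of $H$.

Since $H$ has a free subgroup of $p$-power index and $Z$ is uniquely $p$-divisible, we have $H^2(H,Z)=0$. So the inclusion of $H$ lifts to a homomorphism $\sigma\colon H\to\widetilde G$. The group $G$ acts on $\widetilde G$ by conjugation. Let $T$ be the transversal in Theorem~\ref{t-fill}(c). The subgroups $t\sigma(N)t^{-1}$, $t\in T$, generate a subgroup $\widetilde R$ that maps isomorphically onto $R$. Every $g\in G$ has the form $uth$ with $u\in R$, $t\in T$, $h\in H$, so $g\sigma(N)g^{-1}\leq\widetilde R$. Thus $\widetilde R$ is normal, and $\widetilde G/\widetilde R$ is a central extension of $G/R$ with kernel $Z$.

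Now let $G$ be the fundamental group of a closed orientable surface of genus $2$. It is residually free \cite{bau}, hence admissible by Lemma~\ref{l-resnil}. Since $H^2(G,Z)\ne0$, it has a non-split central extension with kernel $Z$. In the limit we obtain a central extension $\widetilde Q$ of an Engel $p$-group $Q$ with kernel $Z$. The group $\widetilde Q$ is Engel. The extension does not split, because its pullback to $G$ does not.

Every coset of $Z$ in $\widetilde Q$ contains exactly one $p$-element, so the $p$-elements do not form a subgroup. Hence the product of some two of them is a $p$-element multiplied by a non-trivial element of $Z$. If $Z=\mathbb Q$, this product has infinite order. If $Z=\Z/r\Z$, then $\widetilde Q$ is periodic and the order of the product is divisible by $r$.
\end{proof}

\section{Completion of the proof for right Engel elements}\label{s-right}

We use the notation $\Gamma,\f,\Theta,\Phi,\rho$ of \S\,\ref{s-p} with $q=p$, and consider the ascending HNN extension
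$$G=\langle\,\Gamma,c\mid cac^{-1}=a,\ cbc^{-1}=bab^{-1}\,\rangle.$$
We have $b_n=c^nbc^{-n}$, so the pair $(a,b)$ is recurrent in every quotient in which $a\ne b$. Define $\tau$ and $\chi$ by
$$\tau(a)=\tau(b)=0,\quad\tau(c)=1,\qquad\chi(a)=\chi(b)=1,\quad\chi(c)=0.$$
The kernel $K_0$ of $\tau$ is the union of the chain of subgroups $\Gamma_j=c^j\Gamma c^{-j}$, $j\in\Z$. The group $\Gamma$ has the free normal subgroup $\Gamma\cap\ker\chi$ of index $p$. So finitely generated subgroups of $K_0$ are virtually free and residually nilpotent.

\begin{lemma}\label{l-hyp}
The group $G$ is hyperbolic. If $g\in K_0$ has infinite order, then $C_G(g)\leq K_0$.
\end{lemma}

\begin{proof}
Every $\Gamma_j$ is almost malnormal in $K_0$ by Lemma~\ref{l-model}(a). For $g\in K_0$ of infinite order, let $\nu(g)$ be the supremum of the $j$ such that a $K_0$-conjugate of $g$ lies in $\Gamma_j$. Then $\nu(ugu^{-1})=\nu(g)+\tau(u)$ for $u\in G$, and $\nu(g^m)=\nu(g)$ for $m\ne0$ by almost malnormality.

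To see that $\nu(g)$ is finite, we can assume that $g\in\Gamma$. If $ugu^{-1}\in\Gamma_j$ with $u\in K_0$ and $j\geq0$, then $u\in\Gamma$, so the translation length of $g$ on $\Theta$ is at least $2^j$. This bounds $j$.

It follows that $ug^mu^{-1}=g^n$ with $mn\ne0$ implies $u\in K_0$. This proves the second assertion. It also shows that $G$ has no Baumslag--Solitar subgroups. Indeed, a subgroup $\Z^2$ meets $K_0$ non-trivially and so lies in $K_0$. In a subgroup $\langle g,u\mid ug^mu^{-1}=g^n\rangle$ with $m\ne n$ we have $\tau(g)=0$, so this subgroup also lies in $K_0$. Neither of these groups is virtually free.

The subgroup $\ker\chi$ has index $p$ in $G$ and is an ascending HNN extension of the finitely generated free group $\Gamma\cap\ker\chi$. By Mutanguha's theorem \cite{mut}, such an extension is hyperbolic if it has no Baumslag--Solitar subgroups.
\end{proof}

\begin{lemma}\label{l-adm}
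The group $G$ is admissible.
\end{lemma}

\begin{proof}
Every non-trivial finite subgroup is conjugate to $\langle a\rangle$. Since $\chi$ is injective on it, its normalizer equals its centralizer. Thus (A1) holds.

Let $y,w\in K_0$ form a recurrent pair, so that $w_{n+k}=gw_ng^{-1}$ for large $n$, where $g\in C_G(y)$. By Lemma~\ref{l-resnil} we have $g\notin K_0$. By Lemma~\ref{l-hyp}, $y$ has finite order, so $y^p=1$. Suppose that $w^p=1$; we must show that $\chi(w)=1$.

After conjugation we can assume that $y\in\langle a\rangle$. Conjugating further by a power of $c$, we can assume that $w\in\Gamma$. Since the pair is not terminating, $y\ne1$ and $w\notin\langle a\rangle$. Conjugating by a power of $a$, we can also assume that the ray of $(y,w)$ begins with $[o,o']$.

We have $C_{K_0}(y)=\langle a\rangle$, so $C_G(y)=\langle a\rangle\times\langle c\rangle$. Replacing $k,g$ by $pk,g^p$, we can assume that $g$ is a power of $c$. Comparing the distances in \eqref{e-ray} shows that $g=c^k$, and so $v_{n+k}=\Phi^k(v_n)$ for large $n$. Thus the ray of $(y,w)$ is $\Phi^k$-invariant. It contains $\Phi^{tk}[o,o']=\rho_{tk}$ for all $t$, and therefore it is $\rho$.

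For an integer $t\geq1$, let $f(t)$ be the value of $\chi$ on the unique element of $\Gamma$ that fixes $\rho(t)$ and takes $\rho(t-1)$ to $\rho(t+1)$. Let $d=d(o,v_0)$. By \eqref{e-ray} we have $w\rho(t)=\rho(2d-t)$ for $0\leq t\leq d$. Therefore
\begin{equation}\label{e-fold}
f(d)=\chi(w),\qquad f(2d-t)=-f(t)\quad\text{for }0<t<d.
\end{equation}
The same equations hold for the pairs $(a,b_n)$, where $d=2^n$ and $\chi(b_n)=1$. By induction they show that $f$ is the paperfolding sequence: for odd $t$,
$$f(2^et)=\begin{cases}\phantom{-}1&\text{if }t\equiv1\pmod 4,\\ -1&\text{if }t\equiv3\pmod 4.\end{cases}$$

Return to $w$, and write $d=2^ed'$ with $d'$ odd. If $d'>1$, then we can take $t=2^e$ in \eqref{e-fold}. Since $2d'-1\equiv1\pmod4$, this gives $1=-1$ in $\Z/p\Z$, a contradiction. Hence $d=2^e$, and $\chi(w)=f(d)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-right}]
Apply Proposition~\ref{p-limit} to $G$ with $\Omega=\{a,b\}$. We keep the letters $a,b,c$ for the images in $Q$. The group $P=\langle a,b\rangle\leq K$ is a $p$-group, and $a$ has order $p$ because $\chi(a)=1$.

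Let $g\in P$. If $j\not\equiv-1\pmod p$, then the pair $(g,a^{-j})$ is terminating by Proposition~\ref{p-limit}(b). So $[a^j,{}_ng]=1$ for some $n$, and $a^j$ is right Engel. If $j\not\equiv1\pmod p$, then the pair $(a^j,g^{-1}a^jg)$ is terminating for the same reason. Hence so is $(a^j,g^{-1})$, and $a^j$ is left Engel.

Since $c$ commutes with $a$ and $b\ne a$, we have $b_n=c^nbc^{-n}\ne a$ for all $n$. By \eqref{e-eng}, $[b^{-1},{}_na]\ne1$ for all $n$, so $a$ is not left Engel in $P$. By Heineken's result, $a^{-1}$ is not right Engel in $P$. This proves (a) and (b).

Finally, suppose that $a$ has a finite left Engel sink in $P$. By \eqref{e-eng}, two of the $b_n$ coincide, so $b$ commutes with $c^k$ for some $k\geq1$. This relation already holds in one of the admissible groups of which $Q$ is the limit. In that group $c$ has infinite order, since $\tau(c)=1$. So the centralizer of $c^k$ is virtually cyclic and therefore nilpotent. It contains $a$ and $b$, so $(a,b)$ is terminating. This contradiction proves (c).
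\end{proof}

\end{document}
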